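\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\dist}{\mathbf{d}}
\DeclareMathOperator{\osc}{osc}

\title{On the uniqueness of blow-ups for the thin obstacle problem and for harmonic maps into trees in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent\textbf{Abstract:} We prove a Kurdyka--{\L}ojasiewicz gradient inequality for the Dirichlet energy of tree-valued maps on $\Sph^2$ under an $L^2$-constraint. It follows that in three dimensions the blow-up is unique at every point for the thin obstacle problem, for optimal partitions and for harmonic maps into locally finite trees. It also follows that the possible frequencies have no finite accumulation point.
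\end{abstract}

\noindent\textbf{Keywords:} {\L}ojasiewicz--Simon gradient inequality, Signorini problem, optimal partitions, Almgren frequency, o-minimal structures.

\noindent\textbf{MSC(2020):} 35R35 (primary), 58E20, 26D10, 03C64 (secondary).

\section{Introduction}
In the regularity theory of free boundaries, \emph{Almgren's frequency} guarantees that zooming in at a point produces nontrivial homogeneous limits. A setting which covers several classical problems is that of maps into the tree
\[
\Sigma_k:=\{y\in[0,\infty)^k\mid y_iy_j=0\text{ for }i\neq j\},
\]
a union of $k$ rays. For $U\in H^1(B_1;\Sigma_k)$, where $B_1\subset\R^m$ is the unit ball, put
\[
h(r):=\|U(r\,\cdot)\|_{L^2(\Sph^{m-1})},\qquad U_r:=\frac{U(r\,\cdot)}{h(r)},\qquad N(r):=\int_{B_1}|\nabla U_r|^2 .
\]
\begin{thm}[Existence of blow-ups, cf.\ \cite{GS,CL}]\label{thm:classical}
Let $U\not\equiv0$ minimize the Dirichlet energy for its boundary values. Then $N$ is nondecreasing. Every sequence $r_j\to0$ has a subsequence along which $U_{r_j}$ converges to a nonzero minimizer that is homogeneous of degree $\lambda:=N(0+)$.
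\end{thm}
Such a limit is a \emph{blow-up}, and $\lambda$ is the \emph{frequency} of $U$ at the origin. Up to lower order terms, optimal partitions for the first Dirichlet eigenvalue are minimizers of this kind. Solutions of the thin obstacle (or Signorini) problem are minimizers with $k=3$ and a reflection symmetry, see Section~\ref{sec:signorini}. Theorem~\ref{thm:classical} leaves two basic questions unanswered: is the blow-up independent of the subsequence, and can the possible frequencies accumulate?

For $m=2$ the homogeneous solutions are explicit and both questions are settled. For $m\geq3$ there is no classification, and the known answers concern particular frequencies or almost every point.

In the thin obstacle problem, blow-ups are unique at frequency $3/2$ \cite{ACS}, at even frequencies \cite{GP} and at odd frequencies \cite{FRS}. Savin and Yu \cite{SY1} treat half-space profiles of frequency $7/2$ in $\R^3$. Uniqueness also holds at $\mathcal H^{m-2}$-almost every free boundary point \cite{FoSp,CSV3}; see \cite{FrSe} for the corresponding partial regularity. The integers are isolated among the frequencies \cite{CSV1,SY2}, and no frequency lies in an interval $(2j,2j+1)$ \cite{FrSa}.

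For partitions, the free interface is regular at points of frequency $1$ \cite{CL,TT}, no frequency lies in $(1,3/2)$ \cite{ST}, and the singular set is rectifiable \cite{Alper}. Ognibene and Velichkov \cite{OV} proved uniqueness at frequency $3/2$.

To our knowledge, both questions have remained open in general for every $m\geq3$. We answer them for $m=3$, with no assumption on the frequency or on the blow-up. The following class allows for lower order terms and variable coefficients.

\begin{defn}\label{def:almost}
Let $B_1\subset\R^3$. A map $U\in H^1(B_1;\Sigma_k)$ is \emph{almost minimizing at $0$} if there are $K\geq0$ and $\alpha>0$ such that
\begin{equation}\label{eq:almost}
\int_{B_r}|\nabla U|^2\leq(1+Kr^\alpha)\int_{B_r}|\nabla U'|^2+Kr^{1+\alpha}h(r)^2
\end{equation}
for all small $r$ and all $U'\in H^1(B_r;\Sigma_k)$ with the same trace as $U$ on $\partial B_r$. It has \emph{finite order} if $h$ is positive and $N$ is bounded on some interval $(0,r_0)$.
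\end{defn}

\begin{thm}\label{thm:main}
There is a set $\mathcal F\subset[0,\infty)$, having only finitely many elements in each bounded interval, with the following property. Let $k\in\mathbb N$, $B_1\subset\R^3$, and let $U\in H^1(B_1;\Sigma_k)$ be almost minimizing at $0$ and of finite order. Then
\begin{enumerate}[(i)]
\item the limit $\lambda=N(0+)$ exists and belongs to $\mathcal F$,
\item the curve $r\mapsto u_r:=U_r|_{\Sph^2}$ has finite length in $L^2(\Sph^2)$ near $r=0$, and so has a limit $\bar u$,
\item $U_r\to|x|^\lambda\,\bar u(x/|x|)$ strongly in $H^1(B_1)$ as $r\to0$.
\end{enumerate}
\end{thm}

Since the work of Simon \cite{Simon}, the natural route to (ii) has been a gradient inequality for the energy on the cross-section. Write $\|\cdot\|$ for the norm of $L^2(\Sph^2)$. Because of the normalization by $h(r)$, the relevant functional is the \emph{constrained} energy
\[
\E(u):=\int_{\Sph^2}|\nabla u|^2\qquad\text{on}\qquad\M:=\{u\in H^1(\Sph^2;\Sigma_k)\mid\|u\|=1\}.
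\]
Let $d(y,y'):=\sum_i|y_i-y_i'|$ be the path metric of $\Sigma_k$ and let $\dist(u,v):=\|d(u,v)\|$. The size of the constrained gradient is measured by the slope
\[
|\partial\E|(u):=\limsup_{v\in\M,\ \dist(u,v)\to0}\frac{(\E(u)-\E(v))^+}{\dist(u,v)}\in[0,\infty].
\]
We call a continuous nondecreasing function $\mu\colon(0,\infty)\to(0,\infty)$ a \emph{gauge} if $\int_0^1dt/\mu(t)<\infty$. The classical examples are $t^{1-\theta}$ with $\theta\in(0,\frac12]$. Positive constants are gauges, and so are rescalings and finite minima of gauges.

\begin{thm}\label{thm:KL}
For every $k\in\mathbb N$ and $\Lambda\geq0$ there are $t_0>0$ and a gauge $\mu$ such that
\[
\mu\big(|\E(u)-\Lambda|\big)\leq|\partial\E|(u)\qquad\text{for all }u\in\M\text{ with }0<|\E(u)-\Lambda|<t_0 .
\]
\end{thm}

Building on \cite{Chill}, Rupp \cite{Rupp} proved a gradient inequality on the zero set of finitely many analytic constraints in a Banach space. The point of his argument is that the constraints change the linearized problem only by a compact operator, so the Fredholm property and the reduction to finite dimensions survive. Neither his theorem nor its extension in \cite{DRSS} applies here, since $\M$ is not a manifold.

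We too prove a constrained gradient inequality, but we introduce further constraints on purpose. Given an almost critical $u\in\M$, we minimize $\E$ while penalizing the deviation of finitely many moments $\int p|v|^2$ from those of $u$. The Lagrange multipliers of these constraints form a small polynomial potential. The minimizer therefore solves a \emph{linear} Schr\"odinger equation for a two-valued function with a bounded number of branch points. These equations form a Fredholm family with finitely many parameters. We show that the dimension of its kernel is definable in an o-minimal structure, even where branch points collide, and derive the gradient inequality from this.

\begin{rem}
Several other ingredients are adapted from earlier work. The relation between partitions and two-valued eigenfunctions appears in \cite{HH}. The dependence of the eigenvalues on the branch points is studied in \cite{Lena,AFL,TW}. We describe collisions as in \cite{FM}, and we treat small holes by the layer potential method of \cite{Lanza}. The curve selection argument for Theorem~\ref{thm:sections} follows \cite{Kurdyka,BDLS}. Comparison with homogeneous extensions goes back to \cite{Weiss}. Its combination with a constrained {\L}ojasiewicz inequality is used in \cite{CSV2}, and almost minimizers of the thin obstacle problem are studied in \cite{JP}.
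\end{rem}

The plan is the following. Section~\ref{sec:prelim} collects the tools we need. In Section~\ref{sec:matrix} we represent the Fredholm family locally by a matrix and deduce definability. Theorem~\ref{thm:KL} is proven in Section~\ref{sec:KL} and Theorem~\ref{thm:main} in Section~\ref{sec:blowup}. Section~\ref{sec:opt} comments on the hypotheses, and Section~\ref{sec:appl} contains the applications. A lemma on degenerating annuli is proven in the appendix.

\section{Preliminaries}\label{sec:prelim}
\subsection{Maps into trees}
For $y\in\Sigma_k$ put $\hat y_i:=y_i-\sum_{j\neq i}y_j$, so that $|\hat y_i|=|y|$. The gradients of two Sobolev functions agree almost everywhere on the set where the functions agree. Hence every $u\in H^1(\Omega;\Sigma_k)$ satisfies $|\nabla u|=|\nabla\hat u_i|=|\nabla|u||$ almost everywhere, and the same holds for directional derivatives.

For $u,v\in H^1(\Omega;\Sigma_k)$ and $t\in[0,1]$, let $[u,v]_t$ be the map with components $((1-t)\hat u_i+t\hat v_i)^+$. The convexity of the energy \cite{GS} takes the following form.

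\begin{lem}\label{lem:convex}
Let $w:=[u,v]_t$ and $\delta:=d(u,v)$. Then $w\in H^1(\Omega;\Sigma_k)$, $d(u,w)=t\delta$, and almost everywhere
\begin{align*}
|w|^2&=(1-t)|u|^2+t|v|^2-t(1-t)\delta^2,\\
|\nabla w|^2&=(1-t)|\nabla u|^2+t|\nabla v|^2-t(1-t)|\nabla\delta|^2 .
\end{align*}
\end{lem}
\begin{proof}
At each point, $t\mapsto[u,v]_t$ is the constant speed path from $u$ to $v$ in $\Sigma_k$. On the set where $u$ lies on the closed $i$-th ray we have
\begin{equation}\label{eq:line}
|u|=|\hat u_i|,\quad|v|=|\hat v_i|,\quad\delta=|\hat u_i-\hat v_i|,\quad|w|=|(1-t)\hat u_i+t\hat v_i| .
\end{equation}
Both identities follow by expanding squares.
\end{proof}

We will use the regularity theory in two dimensions.

\begin{thm}[{\cite{CTV}, \cite[Theorem 1.1 and Section 8]{TT}; see also \cite{HHT}}]\label{thm:2d}
Let $D\subset\R^2$ be a disc and $c\in C^\infty(\overline D)$. Suppose that $v\in H^1(D;\Sigma_k)$ is not identically zero and satisfies
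\[
(-\Delta+c)v_i\leq0\leq(-\Delta+c)\hat v_i\qquad\text{weakly, for all }i .
\]
Then $v$ is locally Lipschitz. Outside a locally finite set, its zero set consists of $C^{1,\beta}$-curves, $\beta\in(0,1)$, along which $|\nabla v|$ has the same nonzero limit from both sides.
\end{thm}

\subsection{Definable sets}
\emph{Definable} always means definable in $\R_{\mathrm{an},\exp}$. This structure contains the semialgebraic sets, the logarithm, and the restrictions of real analytic functions to compact boxes. It is closed under first order definitions, and it is o-minimal \cite{DMM}.

\begin{prop}[{\cite[Section 4]{DM}}]\label{prop:omin}
\begin{enumerate}[(i)]
\item A definable subset of $\R$ is a finite union of points and intervals.
\item A definable function on $(0,t_0)$ is $C^1$ and monotone on some interval $(0,t_1)$.
\item A definable set is a finite disjoint union of definable $C^1$-submanifolds. Their tangent bundles are definable.
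\item A definable family of nonempty sets admits a definable selection.
\end{enumerate}
\end{prop}

\subsection{Fredholm operators}
\begin{lem}\label{lem:fredholm}
Let $T(p)\colon X\to Y$ be bounded operators between Hilbert spaces, depending continuously in norm on $p\in\R^j$, and let $T(p_0)$ be Fredholm.
\begin{enumerate}[(i)]
\item If $T$ is analytic, then $\dim\ker T(p)$ is a definable function on a neighborhood of $p_0$.
\item If $\dim\ker T(p)$ is constant, then every $x\in\ker T(p_0)$ is the limit as $p\to p_0$ of elements $x_p\in\ker T(p)$.
\end{enumerate}
\end{lem}
\begin{proof}
Split $X=X_0\oplus X_1$ and $Y=Y_0\oplus Y_1$ with $X_0=\ker T(p_0)$ and $Y_1=\operatorname{Im}T(p_0)$. The block $T_{11}(p)\colon X_1\to Y_1$ is invertible near $p_0$. Thus $\ker T(p)$ is the graph of $-T_{11}^{-1}T_{10}$ over the kernel of the finite matrix $T_{00}-T_{01}T_{11}^{-1}T_{10}$. In case (i) this matrix is analytic in $p$. In case (ii) it vanishes, and we take $x_p=x-T_{11}^{-1}T_{10}x$.
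\end{proof}

\subsection{Sections with branch points}
Let $\Pol_n$ be the space of polynomials of degree at most $n$ on $\Sph^2$, with the supremum norm, and put $\osc q:=\max q-\min q$. For even $\ell\geq0$, let $\mathcal C_\ell$ be the set of $\ell$-tuples $a$ of distinct points of $\Sph^2$.

For $a\in\mathcal C_\ell$, let $\mathcal I_a$ be the flat Euclidean line bundle over $\Sph^2\setminus\{a_1,\dots,a_\ell\}$ with holonomy $-1$ around each $a_i$. It is unique up to isomorphism. Let $H_a$ be the Hilbert space of its sections with $\phi,\nabla\phi\in L^2$. Cutting the sphere into finitely many triangles shows that $H_a$ embeds compactly into $L^2$.

For functions, sections and maps alike we write $\E(\phi):=\int_{\Sph^2}|\nabla\phi|^2$ and
\[
\Q_q(\phi):=\int_{\Sph^2}|\nabla\phi|^2+q|\phi|^2 .
\]
The associated bilinear form is denoted by the same symbol. We set
\[
\nu(a,q):=\dim\{\phi\in H_a\mid\Q_q(\phi,\cdot)=0\text{ on }H_a\}.
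\]
Points have zero capacity, so this kernel consists of those $\phi\in H_a$ which solve $\Delta\phi=q\phi$ away from the $a_i$.

\begin{defn}
A \emph{critical section with potential $q\in\Pol_n$} is an element $\phi$ of this kernel, for some $\ell$ and $a\in\mathcal C_\ell$, such that $\|\phi\|=1$ and $|\nabla\phi|$ is bounded.
\end{defn}

\begin{lem}\label{lem:critical}
Let $\phi\in H_a$, $a\in\mathcal C_\ell$, be a critical section with potential $q$, where $\|q\|_\infty\leq L$.
\begin{enumerate}[(i)]
\item We have $\phi\neq0$ almost everywhere, and $\ell\leq\ell_0(L)$.
\item If $\Psi_t$ is a smooth family of diffeomorphisms of $\Sph^2$ with $\Psi_0=\mathrm{id}$, then $\frac{d}{dt}\big|_{t=0}\Q_q(\phi\circ\Psi_t^{-1})=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The section $\phi$ is analytic on a connected set, which gives the first claim. It vanishes somewhere on each small circle around $a_i$. So $|\phi|$ is a Lipschitz function on $\Sph^2$ that vanishes at every $a_i$.

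Let $x$ be a zero of $|\phi|$, let $z$ be a conformal coordinate centered at $x$, and put $z=\zeta^2$. Then $\phi$ becomes a function of $\zeta$ of size $O(|\zeta|^2)$, which is odd if $x$ is a branch point and even otherwise. It solves a Schr\"odinger equation with analytic potential, and the singularity at $\zeta=0$ is removable. Its leading Taylor term is a harmonic polynomial of some degree $n_x\geq2$. Hence its zero set consists of $2n_x$ arcs ending at $0$, and these give $n_x$ arcs ending at $x$. At a branch point $n_x$ is odd, so $n_x\geq3$.

The zero set of $|\phi|$ is thus a finite graph, possibly together with closed curves. By Euler's formula, its complement has at least $\sum_x(n_x/2-1)\geq\ell/2$ components $D$. Testing the equation with $\phi1_D$ shows that $|\phi|1_D$ has Rayleigh quotient at most $L$. These functions are nonzero on disjoint sets. Therefore $\ell/2$ is at most the number of eigenvalues of $-\Delta_{\Sph^2}$ in $[0,L]$, counted with multiplicity.

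(ii) With $X:=\partial_t\Psi_t|_{t=0}$, the derivative equals
\[
\int_{\Sph^2}(|\nabla\phi|^2+q\phi^2)\operatorname{div}X-2\langle\nabla_{\nabla\phi}X,\nabla\phi\rangle+\phi^2\langle X,\nabla q\rangle .
\]
By the equation, this vanishes if $X=0$ near the branch points. Such fields are dense in $W^{1,1}$. The expression is continuous in $X\in W^{1,1}$, because $\phi$ and $\nabla\phi$ are bounded.
\end{proof}

\section{Local representation by a matrix}\label{sec:matrix}
The aim of this section is the following result. The difficulty is that $\mathcal C_\ell$ is not compact: branch points may collide at many different scales.

\begin{thm}\label{thm:definable}
For all $\ell$, $n$ and $L$, the function $\nu$ is definable on $\mathcal C_\ell\times\{q\in\Pol_n\mid\|q\|_\infty\leq L\}$.
\end{thm}

Different scales are separated by degenerating annuli. Let $\mathcal B$ be the Banach space of real-valued series $c(\zeta)=\sum_{i,j\geq0}c_{ij}\zeta^i\bar\zeta^j$ with norm $\sum|c_{ij}|8^{i+j}<\infty$.

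\begin{lem}\label{lem:neck}
There are a neighborhood $O$ of the origin in $\mathcal B\times\R^3$ and an analytic map $P$ from $O$ to the compact operators on $H^{1/2}(\Sph^1)^2$ with the following property. Suppose that $0<\varepsilon<\frac14$ and $p:=(c,\varepsilon,\varepsilon\log\varepsilon,1/\log\varepsilon)\in O$. Then $-\Delta+c$ is coercive on $H^1_0(\{|\zeta|<1\})$, and every $H^1$-solution of $\Delta\phi=c\phi$ on $\{\varepsilon<|\zeta|<1\}$ satisfies
\[
\big(\phi(\cdot/\sqrt2),\,\phi(\sqrt2\,\varepsilon\,\cdot)\big)=P(p)\big(\phi(\cdot),\,\phi(\varepsilon\,\cdot)\big)\qquad\text{on }\Sph^1 .
\]
\end{lem}
\begin{proof}
The proof is given in Appendix~\ref{sec:neck}.
\end{proof}

Next we introduce coordinates near collisions. A \emph{cluster tree} is a tree with a root $o$ and leaves $\{1\},\dots,\{\ell\}$, in which every other vertex has at least two children. These other vertices are called \emph{clusters}. We identify a cluster with the union of the leaves below it.

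Fix a cluster tree and a stereographic coordinate $z$, and let $a\in\mathcal C_\ell$ avoid the pole. Put $z_o:=0$ and $r_o:=1$. For a vertex $J\neq o$ with parent $I$, put
\[
z_J:=a_{\min J},\quad r_J:=\operatorname{diam}\{a_i\mid i\in J\},\quad b_J:=\frac{z_J-z_I}{r_I},\quad\rho_J:=\frac{r_J}{r_I}.
\]
A \emph{limit datum} consists of a stereographic coordinate, a cluster tree, a polynomial $q^0\in\Pol_n$ and points $b_J^0\in\mathbb C$ for $J\neq o$. We require that siblings have distinct $b_J^0$, and that $|b_J^0|\leq1$ unless the parent of $J$ is $o$. The \emph{$\eta$-chart} of the datum is the semialgebraic set of all $(a,q)$ such that
\[
\|q-q^0\|_\infty<\eta,\qquad|b_J-b_J^0|<\eta,\qquad\rho_J<\eta\qquad\text{for all }J\neq o .
\]

\begin{prop}\label{prop:chart}
For every limit datum there is $\eta>0$ such that $\nu$ is definable on its $\eta$-chart.
\end{prop}
\begin{proof}
In the coordinate $z$ the equation reads $\Delta\phi=\tilde q\phi$, where $\tilde q=4q/(1+|z|^2)^2$. Choose $s\in(0,\frac14)$ so small that the closed discs $\overline B_{4s}(b_J^0)$ of siblings are disjoint. We will decrease $s$ once more in Step 2. After that, $\eta$ is chosen small depending on $s$.

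\emph{Step 1: Decomposition of the sphere.} For the root or a cluster $I$, use the coordinate $x=(z-z_I)/r_I$. Let $\Omega_I$ be obtained from $\Sph^2$ if $I=o$, and from $\{|x|<4\}$ otherwise, by removing the discs $\{|x-b_J|\leq s\}$ for all clusters $J$ that are children of $I$. For a cluster $J$ with parent $I$, let
\[
A_J:=\{2r_J<|z-z_J|<2sr_I\}.
\]
For small $\eta$ these sets cover $\Sph^2$. The $\Omega_I$ are pairwise disjoint, and so are the $A_J$. The annuli contain no branch points, and the branch points in $\Omega_I$ correspond to the leaves that are children of $I$. The annulus $A_J$ meets only $\Omega_J$ and $\Omega_I$, in the two \emph{overlaps}
\[
\{2r_J<|z-z_J|<4r_J\}\qquad\text{and}\qquad\{sr_I<|z-z_J|<2sr_I\}.
\]

For each cluster put $\varepsilon_J:=(\rho_J/s)^{1/2}$. Let $p$ be the vector formed by $q$, by all $b_J$, and by the triples $(\varepsilon_J,\varepsilon_J\log\varepsilon_J,1/\log\varepsilon_J)$. It is a definable function of $(a,q)$. As $\eta\to0$, it tends uniformly to the point $p_0$ formed by $q^0$, the $b_J^0$ and zeros. All $r_I$ and $z_J$ are polynomials in $p$.

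\emph{Step 2: The annuli.} Substitute $z=z_J+2sr_I\zeta^2$. Sections over $A_J$ become functions on $\{\varepsilon_J<|\zeta|<1\}$ of parity $(-1)^{|J|}$. The equation becomes $\Delta\phi=c_J\phi$ with the even potential
\[
c_J(\zeta)=16s^2r_I^2|\zeta|^2\,\tilde q(z_J+2sr_I\zeta^2).
\]
If $s$ is small, then $c_J\in\mathcal B$ depends analytically on $p$ near $p_0$, and its norm is small enough for Lemma~\ref{lem:neck} to apply. In particular, the Dirichlet problem is uniquely solvable on $A_J$ and on both overlaps.

The circles $|\zeta|=1/\sqrt2$ and $|\zeta|=\sqrt2\varepsilon_J$ correspond to the boundary circles of $\Omega_I$ and $\Omega_J$ inside $A_J$. Denote their union by $\Gamma_J$. Restrict $P$ to functions of parity $(-1)^{|J|}$ and compose it with the projection onto such functions. This gives compact operators $P_J(p)$, analytic near $p_0$, which map the trace of a solution on $\partial A_J$ to its trace on $\Gamma_J$.

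\emph{Step 3: The remaining pieces.} Let $\Omega_I^0$ be defined like $\Omega_I$ in the coordinate $x$, with $b_J^0$ in place of $b_J$. Take $\chi\in C_c^\infty(B_{4s})$ with $\chi=1$ on $B_{3s}$. We pull back from $\Omega_I$ to $\Omega_I^0$ by the diffeomorphism
\[
x\mapsto x+\sum_{J\text{ child of }I}(b_J-b_J^0)\,\chi(x-b_J^0).
\]
On each overlap it is a translation or the identity.

On $\Omega_I^0$, punctured at the leaves, fix a flat bundle with holonomy $(-1)^{|J|}$ around each child $J$. Fix also identifications with the bundles of Step 2 on the overlaps. The glued bundle has holonomy $-1$ around every $a_i$, so it is $\mathcal I_a$. Thus the $H^1$-sections over $\Omega_I$ form a Hilbert space $X_I$ which does not depend on $p$, and neither do the trace maps to the circles of Step 2.

The pull-back $\Q_I(p)$ of $\Q_q$ is a uniformly elliptic form on $X_I$. Its coefficients are analytic functions of $p$ near $p_0$ with values in $L^\infty$. Indeed, the diffeomorphism is affine in the $b_J$, and the potential in the coordinate $x$ is $r_I^2\tilde q(z_I+r_Ix)$. Near the pole the diffeomorphism is the identity, and we use the round metric and the potential $q$ there.

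\emph{Step 4: The Fredholm family.} Let $X_I^0\subset X_I$ consist of the sections with zero trace on the boundary circles. For $\phi=(\phi_I)\in\bigoplus_IX_I$, define
\[
T(p)\phi:=\Big(\big(\Q_I(p)(\phi_I,\cdot)|_{X_I^0}\big)_I,\ \big(\phi|_{\Gamma_J}-P_J(p)(\phi|_{\partial A_J})\big)_J\Big).
\]
This is an element of $\bigoplus_I(X_I^0)^*\oplus\bigoplus_JH^{1/2}(\Gamma_J)$, and $T$ is analytic near $p_0$. The $\Gamma_J$ together make up all boundary circles of the $\Omega_I$. So without the terms $P_J$, the operator $T(p_0)$ is a direct sum of Dirichlet problems. These are Fredholm by the Lax--Milgram theorem and the compact embedding into $L^2$. Since the $P_J$ are compact, $T(p_0)$ is Fredholm.

If $p$ comes from a point $(a,q)$ of the chart, then $\dim\ker T(p)=\nu(a,q)$. Indeed, restriction maps global solutions injectively into $\ker T(p)$. Conversely, let $T(p)\phi=0$, and solve the Dirichlet problem on each $A_J$ with data $\phi|_{\partial A_J}$. Each overlap is bounded by one circle of $\partial A_J$ and one circle of $\Gamma_J$, and the new solution agrees with $\phi$ on both. By uniqueness they agree on the overlap, so the pieces form a global solution.

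The claim now follows from Lemma~\ref{lem:fredholm}~(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:definable}]
Fix $\ell+1$ stereographic coordinates with distinct poles. We claim that every sequence $(a^j,q^j)$ with $\|q^j\|_\infty\leq L$ has a subsequence converging to a limit datum in one of these coordinates. By this we mean that $q\to q^0$, $b_J\to b_J^0$ and $\rho_J\to0$.

First arrange that $q^j$ and all $a_i^j$ converge, and pick a pole which is not one of the limits. Group the indices according to their limits. These groups are the children of $o$. For each group $I$ with at least two elements, pass to a subsequence along which the points $(a_i^j-z_I)/r_I$, $i\in I$, converge, and group again. At least two groups arise, because these points form a set of diameter one. So the process ends, which proves the claim.

To each limit datum attach the chart from Proposition~\ref{prop:chart}. There are finitely many coordinates and trees. By Lindel\"of's theorem, we can therefore select countably many charts such that every sequence converging to a limit datum eventually lies in one of them. Suppose that no finite number of them covers $\mathcal C_\ell\times\{\|q\|_\infty\leq L\}$. Then we could pick $(a^j,q^j)$ outside the first $j$ charts, contradicting the claim. Hence finitely many charts suffice, and $\nu$ is definable.
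\end{proof}

\section{Proof of the gradient inequality}\label{sec:KL}
We first prove the inequality for critical sections, where the oscillation of the potential plays the role of the gradient. Then we reduce the general case to this one by imposing constraints.

\begin{thm}\label{thm:sections}
For all $n$, $L$ and $\Lambda$ there are $t_1>0$ and a gauge $\mu_1$ with the following property. If $\phi$ is a critical section with potential $q\in\Pol_n$, where $\|q\|_\infty\leq L$, and if $0<|\E(\phi)-\Lambda|<t_1$, then
\[
\mu_1\big(|\E(\phi)-\Lambda|\big)\leq\osc q .
\]
\end{thm}
\begin{proof}
By Theorem~\ref{thm:definable} and Proposition~\ref{prop:omin}, we can split the sets $\mathcal C_\ell\times\{\|q\|_\infty\leq L\}$, for $\ell\leq\ell_0(L)$, into finitely many definable $C^1$-submanifolds $S$ on which $\nu$ is constant. Let $\mathcal L_S$ be the definable set of all $(a,q,g)$ with $(a,q)\in S$ and $g\in\Pol_n^*$ such that
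\begin{equation}\label{eq:conormal}
g(1)=1,\qquad|g|_{\Pol_n^*}\leq1,\qquad g(\dot q)=0\ \text{ for all }(\dot a,\dot q)\in T_{(a,q)}S .
\end{equation}

\emph{Step 1.} Let $\phi\in H_a$ be as in the statement. By Lemma~\ref{lem:critical}~(i), $(a,q)$ lies in some $S$. Put $g(f):=\int f\phi^2$ for $f\in\Pol_n$, so that $\E(\phi)=-g(q)$. We claim that $(a,q,g)\in\mathcal L_S$. Only the last condition in \eqref{eq:conormal} needs a proof.

Let $(a(t),q(t))$ be a $C^1$-curve in $S$ through $(a,q)$. Choose diffeomorphisms $\Psi_{a'}$ of $\Sph^2$, depending smoothly on $a'$ near $a$, with $\Psi_a=\mathrm{id}$ and $\Psi_{a'}(a_i)=a_i'$. Then
\[
Q_t(\psi):=\Q_{q(t)}\big(\psi\circ\Psi_{a(t)}^{-1}\big)
\]
is a $C^1$-family of symmetric Fredholm forms on $H_a$, and the dimension of its kernel is constant. By Lemma~\ref{lem:fredholm}~(ii) there are $\phi_t\in\ker Q_t$ with $\phi_t\to\phi$. By symmetry, $(Q_t-Q_0)(\phi_t,\phi)=0$. Dividing by $t$ and letting $t\to0$ gives $\dot Q_0(\phi)=0$. The motion of the branch points does not contribute to this derivative, by Lemma~\ref{lem:critical}~(ii). Hence $\int\dot q\,\phi^2=0$, as claimed.

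\emph{Step 2.} Fix $S$ and a sign. For $t>0$ let $\mathcal L(t)$ be the set of points of $\mathcal L_S$ with $-g(q)=\Lambda\pm t$. By Proposition~\ref{prop:omin}~(i), $\mathcal L(t)$ is either empty for all small $t$ or nonempty for all small $t$. Only the second case matters.

Put $\mu(t):=\inf_{\mathcal L(t)}\osc q$, and select a definable curve $(a(t),q(t),g(t))\in\mathcal L(t)$ with $\osc q(t)\leq\mu(t)+t$. For small $t$ the curve is $C^1$, and the coordinates of $g$ are monotone and bounded. Thus $|\dot g|$ is integrable near $0$. By \eqref{eq:conormal} we have $g(\dot q)=0$ and $\dot g(1)=0$. Differentiating $-g(q)=\Lambda\pm t$ therefore gives
\[
1=|\dot g(q)|=|\dot g(q-\min q)|\leq|\dot g|\,(\mu(t)+t).
\]
So $1/(\mu(t)+t)$ is integrable near $0$. Since $1/t$ is not, Proposition~\ref{prop:omin}~(i) shows that $\mu(t)\geq t$ for small $t$. Hence $1/\mu$ is integrable near $0$.

Near $0$ the function $\mu$ is also continuous and monotone, so it is bounded below there by a gauge. Let $\mu_1$ be the minimum of these finitely many gauges. Step 1 then yields the claim.
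\end{proof}

\begin{cor}\label{cor:spectrum}
Let $\mathcal F$ be the set of all $\lambda\geq0$ for which there is a critical section with the constant potential $-\lambda(\lambda+1)$. Then $\mathcal F$ has only finitely many elements in each bounded interval.
\end{cor}
\begin{proof}
Such a section has energy $\lambda(\lambda+1)$, and $\osc q=0$. By Theorem~\ref{thm:sections} with $L=\Lambda+1$, these energies cannot accumulate at any $\Lambda\geq0$.
\end{proof}

We now return to maps into $\Sigma_k$.

\begin{lem}\label{lem:EL}
Let $V\in\Pol_n$ and $v\in\M$. Suppose that there is a constant $C$ such that
\[
\Q_V(v)\leq\Q_V(w)+C\,\dist(v,w)^2\qquad\text{for all }w\in\M\text{ with }\dist(v,w)\text{ small}.
\]
Then $|v|=|\phi|$ for a critical section $\phi$ with potential $q:=V-\Q_V(v)$. In particular, $\E(v)=\E(\phi)$, and $v\neq0$ almost everywhere.
\end{lem}
\begin{proof}
We have $\Q_q(v)=0$. Since $\dist(v,w/\|w\|)\leq2\dist(v,w)$, homogeneity gives
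\[
\Q_q(w)\geq-C'\dist(v,w)^2\qquad\text{for all }w\in H^1(\Sph^2;\Sigma_k)\text{ with }\dist(v,w)\text{ small}.
\]
Let $\psi\geq0$ be smooth and $t>0$. We use two competitors, both satisfying $d(v,w)\leq t\psi$.

Replacing $v_i$ by $(v_i-t\psi)^+$ gives $\Q_q(w)\leq-2t\Q_q(v_i,\psi)+O(t^2)$. Hence $\Q_q(v_i,\psi)\leq0$.

Taking $w_i=(\hat v_i+t\psi)^+$ and $w_j=(v_j-t\psi)^+$ for $j\neq i$ gives $|w|=|\hat v_i+t\psi|$. Thus $\Q_q(w)=2t\Q_q(\hat v_i,\psi)+O(t^2)$, and $\Q_q(\hat v_i,\psi)\geq0$.

So Theorem~\ref{thm:2d} applies on large discs in stereographic coordinates. The map $v$ is Lipschitz, and $|v|$ solves $\Delta|v|=q|v|$ where it is positive. Outside a finite set $Z$, changing the sign of $|v|$ on one side of the zero set produces a local $C^1$-solution. These local solutions are analytic, and therefore determined by $|v|$ up to sign. They define a flat line bundle over $\Sph^2\setminus Z$ and a section $\phi$ with $|\phi|=|v|$ and bounded gradient. The points of $Z$ with trivial holonomy are removable, and the number of the others is even.
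\end{proof}

\begin{lem}\label{lem:slope}
Let $u,v\in\M$, $\delta:=d(u,v)$ and $\gamma:=|\partial\E|(u)<\infty$. Then
\[
\E(u)+\|\nabla\delta\|^2\leq\E(v)+\E(u)\|\delta\|^2+3\gamma\|\delta\| .
\]
\end{lem}
\begin{proof}
By Lemma~\ref{lem:convex}, $\|[u,v]_t\|^2=1-t(1-t)\|\delta\|^2$. For small $t$, the map $w_t:=[u,v]_t/\|[u,v]_t\|\in\M$ thus satisfies
\[
\E(w_t)=\E(u)+t\big(\E(v)-\E(u)-\|\nabla\delta\|^2+\E(u)\|\delta\|^2\big)+O(t^2).
\]
Since $\|\delta\|\leq2$, we also have $\dist(u,w_t)\leq t\|\delta\|+t\|\delta\|^2\leq3t\|\delta\|$. Now let $t\to0$ in the definition of the slope.
\end{proof}

The next lemma says that finitely many quadratic constraints make the energy coercive near almost critical points. Let $\Pi_n$ be the $L^2$-orthogonal projection onto $\Pol_n$.

\begin{lem}\label{lem:coercive}
For all $k$ and $\Lambda$ there is $n\in\mathbb N$ with the following property. Let $u,v\in\M$ and $\delta:=d(u,v)$. If $\E(u)\leq\Lambda+1$, $|\partial\E|(u)\leq\frac1n$ and $\|\delta\|\leq\frac1n$, then
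\[
(\Lambda+2)\|\delta\|^2\leq\|\nabla\delta\|^2+n\big\|\Pi_n(|v|^2-|u|^2)\big\|^2 .
\]
\end{lem}
\begin{proof}
Suppose that for every $n$ the inequality fails for some $u^n,v^n$, and put $\delta_n:=d(u^n,v^n)$. Then $\|\delta_n\|>0$, and $\delta_n/\|\delta_n\|$ is bounded in $H^1$. Along a subsequence, $u^n\to\bar u\in\M$ and $\delta_n/\|\delta_n\|\to\bar\delta$, weakly in $H^1$ and strongly in $L^2$. In particular $\|\bar\delta\|=1$.

Passing to the limit in Lemma~\ref{lem:slope} gives $\E(\bar u)\leq\E(w)+(\Lambda+1)\dist(\bar u,w)^2$ for all $w\in\M$. Hence $\bar u\neq0$ almost everywhere, by Lemma~\ref{lem:EL}.

Consider $f_n:=\sum_iu^n_i(\hat u^n_i-\hat v^n_i)\in W^{1,1}(\Sph^2)$. By \eqref{eq:line},
\[
|f_n|=|u^n|\delta_n,\qquad|u^n|^2-|v^n|^2=2f_n-\delta_n^2 .
\]
The first identity gives $|\nabla f_n|\leq|\nabla u^n|\delta_n+|u^n||\nabla\delta_n|$. So $f_n/\|\delta_n\|$ is bounded in $W^{1,1}$. A subsequence converges in $L^1$ to a function $f$ with $|f|=|\bar u|\bar\delta$.

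The failure of the inequality implies $\|\Pi_n(|v^n|^2-|u^n|^2)\|=o(\|\delta_n\|)$. Also $\int\delta_n^2=o(\|\delta_n\|)$. By the second identity, $f$ is therefore orthogonal to all polynomials. Hence $f=0$, and so $\bar\delta=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:KL}]
Let $n$ be as in Lemma~\ref{lem:coercive}. Constants will depend only on $n$ and $\Lambda$. Let $u\in\M$ satisfy $t:=|\E(u)-\Lambda|\in(0,1)$, and put $\gamma:=|\partial\E|(u)$. We may assume that $\gamma<\frac1{3n}$.

Consider the constraint map
\[
\G\colon\M\to\Pol_n,\qquad\G(w):=\Pi_n(|w|^2-|u|^2).
\]
It is Lipschitz with respect to $\dist$, because $\int\big||w|^2-|w'|^2\big|\leq2\dist(w,w')$. By the direct method, the functional $\E+n\|\G\|^2$ has a minimizer $v$ on $\{w\in\M\mid\dist(u,w)\leq\frac1n\}$. Put $\delta:=d(u,v)$.

Comparison with $u$ gives $\E(v)+n\|\G(v)\|^2\leq\E(u)$. Together with Lemmas~\ref{lem:coercive} and~\ref{lem:slope}, this yields
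\[
(\Lambda+2)\|\delta\|^2\leq\|\nabla\delta\|^2+n\|\G(v)\|^2\leq(\Lambda+1)\|\delta\|^2+3\gamma\|\delta\| .
\]
Thus $\|\delta\|\leq3\gamma<\frac1n$. Using Lemma~\ref{lem:slope} again, we obtain
\begin{equation}\label{eq:close}
0\leq\E(u)-\E(v)\leq9(\Lambda+2)\gamma^2 .
\end{equation}

The Lagrange multiplier $V:=2n\G(v)\in\Pol_n$ satisfies $\|V\|_\infty\leq C\gamma$. Every $w\in\M$ close to $v$ is admissible, and expanding the square gives
\[
\Q_V(v)\leq\Q_V(w)+n\|\G(w)-\G(v)\|^2 .
\]
By Lemma~\ref{lem:EL}, $\E(v)$ is the energy of a critical section whose potential $q\in\Pol_n$ satisfies $\osc q\leq2C\gamma$ and $\|q\|_\infty\leq L:=\Lambda+1+2C$.

Let $t_1$ and $\mu_1$ be given by Theorem~\ref{thm:sections}, and suppose that $t<t_1/2$. If $t>18(\Lambda+2)\gamma^2$, then \eqref{eq:close} gives $t/2\leq|\E(v)-\Lambda|\leq2t$, and so $\mu_1(t/2)\leq2C\gamma$. In all cases,
\[
\gamma\geq\min\Big\{\frac1{3n},\ \Big(\frac{t}{18(\Lambda+2)}\Big)^{1/2},\ \frac{\mu_1(t/2)}{2C}\Big\},
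\]
and the right hand side is a gauge.
\end{proof}

\section{Uniqueness of blow-ups}\label{sec:blowup}
In this section $B_1\subset\R^3$, and $U$ is almost minimizing at $0$ with $h>0$ on some interval $(0,r_0)$. On this interval, $h$, $N$ and $r\mapsto u_r\in L^2(\Sph^2;\R^k)$ are locally absolutely continuous. Moreover, $u_r\in\M$ for almost every $r$. Put $M(r):=rh'(r)/h(r)$.

\begin{lem}\label{lem:frequency}
For almost every small $r$ we have
\begin{equation}\label{eq:Nprime}
rN'=\E(u_r)-N(N+1)+\|r\partial_ru_r\|^2+(M-N)^2 .
\end{equation}
Furthermore, for all $v\in\M$,
\begin{equation}\label{eq:compare}
\frac{\E(u_r)-\E(v)}{2N+2}\leq\E(u_r)-N(N+1)+(N+1)^2\big(\dist(u_r,v)^2+2Kr^\alpha\big).
\end{equation}
\end{lem}
\begin{proof}
Let $D(r):=\int_{B_r}|\nabla U|^2$, so that $N=D/(rh^2)$. Since $U(r\,\cdot)=hu_r$ and $\|u_r\|=1$,
\[
D'=h^2\big(M^2+\|r\partial_ru_r\|^2+\E(u_r)\big).
\]
Inserting this into $rN'=D'/h^2-N-2NM$ gives \eqref{eq:Nprime}.

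Now fix $r$, and write $u=u_r$ and $N=N(r)$. For $0<t\leq1$ and $\theta\in\Sph^2$ define
\[
W(t\theta):=t^N[u,v]_{1-t}(\theta).
\]
This map has the same trace as $U_r$. Put $\beta:=(N+1)t$. Where $u$ lies on the $i$-th ray, \eqref{eq:line} gives
\begin{align*}
|\partial_tW|^2&=t^{2N-2}\big(\beta\hat u_i+(N-\beta)\hat v_i\big)^2\\
&=t^{2N-2}\big(N\beta|u|^2+N(N-\beta)|v|^2-\beta(N-\beta)\,d(u,v)^2\big).
\end{align*}
The integral of this over $\Sph^2$ is at most $t^{2N-2}\big(N^2+(N+1)^2\dist(u,v)^2\big)$. By Lemma~\ref{lem:convex}, $\E([u,v]_{1-t})\leq t\E(u)+(1-t)\E(v)$. Hence $W\in H^1(B_1;\Sigma_k)$ and
\[
(2N+1)\int_{B_1}|\nabla W|^2\leq N^2+(N+1)^2\dist(u,v)^2+\E(u)+\frac{\E(v)-\E(u)}{2N+2}.
\]
On the other hand, rescaling \eqref{eq:almost} yields $\int_{B_1}|\nabla W|^2\geq N-(N+1)Kr^\alpha$. These two estimates imply \eqref{eq:compare}.
\end{proof}

\begin{rem}\label{rem:exact}
A minimizer which does not vanish identically near $0$ has finite order. Indeed, $h(r)=0$ would force $U=0$ on $B_r$. Moreover, \eqref{eq:Nprime} and \eqref{eq:compare} with $K=0$ and $v=u_r$ give $N'\geq0$.
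\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal F$ be the set from Corollary~\ref{cor:spectrum}. It does not depend on $k$.

\emph{Step 1: Monotonicity.} Since $N$ is bounded, \eqref{eq:compare} with $v=u_r$ gives $\E(u_r)-N(N+1)\geq-Cr^\alpha$. Define $\kappa(r)>0$ by
\[
\kappa(r)^2:=|\E(u_r)-N(N+1)|+r^\alpha .
\]
By \eqref{eq:Nprime}, there is a constant $C_1$ such that
\begin{equation}\label{eq:mono}
r\frac{d}{dr}\big(N+C_1r^\alpha\big)\geq\kappa^2+\|r\partial_ru_r\|^2+(M-N)^2 .
\end{equation}
Hence $\lambda:=N(0+)$ exists. The function $e(r):=N(r)+C_1r^\alpha-\lambda$ is positive and increasing, with $e(0+)=0$. Put $\Lambda:=\lambda(\lambda+1)$.

\emph{Step 2: Finite length.} By \eqref{eq:compare}, there is $C_2>0$ such that for almost every small $r$,
\begin{equation}\label{eq:approx}
\E(u_r)\leq\E(v)+C_2\big(\kappa^2+\dist(u_r,v)^2\big)\qquad\text{for all }v\in\M .
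\end{equation}
Let $w$ minimize $\E+2C_2\dist(u_r,\cdot)^2$ on $\M$. Comparing with $u_r$ and using \eqref{eq:approx}, we find
\[
\dist(u_r,w)\leq\kappa,\qquad0\leq\E(u_r)-\E(w)\leq2C_2\kappa^2 .
\]
Minimality and the triangle inequality give $|\partial\E|(w)\leq4C_2\kappa$. Moreover,
\[
\E(w)-\Lambda=e\,(2\lambda+1+e)+O(\kappa^2).
\]
Thus either $e\leq C\kappa^2$, or $e/2\leq\E(w)-\Lambda\leq Ce$. In the second case Theorem~\ref{thm:KL} gives $\mu(e/2)\leq4C_2\kappa$, provided that $r$ is small.

So there is a gauge $\tilde\mu$ such that $\kappa(r)\geq\tilde\mu(e(r))$ for almost every $r$ in some interval $(0,r_1)$. By \eqref{eq:mono},
\[
e'\geq2\kappa\|\partial_ru_r\|\geq2\tilde\mu(e)\|\partial_ru_r\| .
\]
Therefore
\[
\int_0^{r_1}\|\partial_ru_r\|\,dr\leq\frac12\int_0^{e(r_1)}\frac{dt}{\tilde\mu(t)}<\infty .
\]
This proves (ii).

\emph{Step 3: The limit.} By \eqref{eq:mono}, $\int_0^{r_1}\kappa^2\,dr/r<\infty$. So we can choose $r_j\to0$ such that \eqref{eq:approx} holds at $r_j$ and $\kappa(r_j)\to0$. Then $\E(u_{r_j})\to\Lambda$. It follows that $\bar u\in\M$ and
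\[
\E(\bar u)\leq\Lambda\leq\E(v)+C_2\dist(\bar u,v)^2\qquad\text{for all }v\in\M .
\]
Taking $v=\bar u$ gives $\E(\bar u)=\Lambda$. Lemma~\ref{lem:EL} with $V=0$ now shows that $\lambda\in\mathcal F$, which is (i).

By \eqref{eq:mono} we also have $\int_0^{r_1}(M-N)^2\,dr/r<\infty$. Hence $h(rt)/h(r)\to t^\lambda$ as $r\to0$, locally uniformly in $t>0$. Together with (ii), this shows that $U_r\to\bar U:=|x|^\lambda\bar u(x/|x|)$ in $L^2$ on annuli. The $U_r$ are bounded in $H^1(B_1)$, so they converge weakly to $\bar U$. Finally,
\[
\int_{B_1}|\nabla\bar U|^2=\frac{\lambda^2+\Lambda}{2\lambda+1}=\lambda=\lim_{r\to0}\int_{B_1}|\nabla U_r|^2 .
\]
So the convergence is strong, which proves (iii).
\end{proof}

\section{Optimality discussion}\label{sec:opt}
The power $r^\alpha$ in \eqref{eq:almost} cannot be replaced by an arbitrary modulus of continuity, even for $\Sigma_2\cong\R$.

\begin{example}
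Near $0$, let $U(x):=x_1\cos\vartheta(|x|)+x_2\sin\vartheta(|x|)$ with $\vartheta(r):=\log\log(1/r)$. Then \eqref{eq:almost} holds with $|\log r|^{-2}$ in place of $r^\alpha$, and $N(r)\to1$. However, $U_r$ has no limit.
\end{example}
\begin{proof}
We have $\int_{B_r}|\nabla U|^2=\frac{4\pi}{3}\int_0^r t^2\big(3+|\log t|^{-2}\big)\,dt$. The harmonic extension of $U|_{\partial B_r}$ is linear and has energy $\frac{4\pi}3r^3$. This gives the first two claims. The trace $u_r$ is a fixed multiple of $x_1\cos\vartheta(r)+x_2\sin\vartheta(r)$, and $\vartheta(r)\to\infty$.
\end{proof}

\begin{rem}
Our results have three limitations.
\begin{enumerate}[(i)]
\item The proof needs a two-dimensional cross-section, so that the branch set is finite. We make no claim for $m\geq4$.
\item Because of the logarithms in Lemma~\ref{lem:neck}, our argument does not show that the gauge in Theorem~\ref{thm:KL} is a power. We therefore obtain no explicit rate of convergence.
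\item We do not determine the set $\mathcal F$.
\end{enumerate}
\end{rem}

\section{Applications}\label{sec:appl}
We say that a function or map has a \emph{unique blow-up at $x_0$} if its normalized rescalings around $x_0$ converge strongly in $H^1(B_1)$, as $r\to0$, to a nonzero homogeneous limit.

\subsection{The thin obstacle problem}\label{sec:signorini}
Let $B_1\subset\R^3$. Consider the functions in $H^1(B_1)$ which are even in $x_3$ and nonnegative on $\{x_3=0\}$. A \emph{solution of the thin obstacle problem} is a function in this class which minimizes the Dirichlet energy for its boundary values.

\begin{thm}
Let $W$ be a solution of the thin obstacle problem in $B_1\subset\R^3$. Let $x_0\in B_1\cap\{x_3=0\}$ be a point near which $W$ does not vanish identically, for instance any free boundary point. Then $W$ has a unique blow-up at $x_0$, and its frequency belongs to $\mathcal F$.
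\end{thm}
\begin{proof}
The negative part $W^-$ has zero trace on $\{x_3=0\}$. Hence
\[
U:=\big(W^+,\ W^-1_{\{x_3>0\}},\ W^-1_{\{x_3<0\}}\big)\in H^1(B_1;\Sigma_3).
\]
We have $W=\hat U_1$, so $U$ and $W$ have the same modulus and the same energy.

Let $U'$ be a minimizer in $H^1(B_1;\Sigma_3)$ with the boundary values of $U$. It is unique, by Lemma~\ref{lem:convex} with $t=\frac12$. So it is invariant under the reflection in $x_3$ combined with the exchange of the last two components. Thus $U_2'$ and $U_3'$ have the same trace on $\{x_3=0\}$. Since their product is zero, both traces vanish.

It follows that $\hat U_1'$ is a competitor for $W$, and so the energy of $U'$ is at least that of $U$. Hence $U$ is a minimizer. Remark~\ref{rem:exact} and Theorem~\ref{thm:main} apply to $U$ at $x_0$. The claim follows because $W=\hat U_1$ depends linearly on $U$.
\end{proof}

\subsection{Optimal partitions}
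Let $\Omega\subset\R^3$ be a bounded domain. Minimizing the sum of the first Dirichlet eigenvalues of $k$ disjoint open subsets of $\Omega$ amounts to minimizing $\int_\Omega|\nabla U|^2$ among all $U\in H_0^1(\Omega;\Sigma_k)$ with $\int_\Omega U_i^2=1$ for each $i$, see \cite{CL}.

\begin{thm}
Every such minimizer has a unique blow-up at every point $x_0\in\Omega$, and its frequency belongs to $\mathcal F$.
\end{thm}
\begin{proof}
Assume that $x_0=0$, and let $U'$ agree with $U$ outside a small ball $B_r$. Put $\beta:=\int_{B_r}|U|^2$, so that $\int_\Omega(U_i')^2\geq1-\beta$. Normalizing the components of $U'$ and comparing with $U$ gives
\[
\int_{B_r}|\nabla U|^2-\int_{B_r}|\nabla U'|^2\leq\beta\int_\Omega|\nabla U|^2 .
\]
By Poincar\'e's inequality, $\beta\leq Cr^3h(r)^2+Cr^2\int_{B_r}|\nabla U|^2$. So \eqref{eq:almost} holds with $\alpha=2$. The almost monotonicity of the frequency \cite{CL,TT} shows that $h$ is positive and $N$ is bounded for small $r$. Now apply Theorem~\ref{thm:main}.
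\end{proof}

\subsection{Harmonic maps into trees}
\begin{thm}
Let $U$ be a nonconstant locally energy minimizing map from a connected smooth Riemannian $3$-manifold into a locally finite metric tree. Then, in normal coordinates, $U$ has a unique blow-up at every interior point $x_0$, and its order at $x_0$ belongs to $\mathcal F$.
\end{thm}
\begin{proof}
By \cite{GS}, $U$ is locally Lipschitz and has finite order at $x_0$. A small closed ball around $U(x_0)$ is isometric to a ball around the vertex of some $\Sigma_k$. The nearest point projection of $\Sigma_k$ onto this ball does not increase the energy. So near $x_0$ we may regard $U$ as a minimizer with values in $\Sigma_k$. In normal coordinates the metric is $\delta_{ij}+O(|x|^2)$, which gives \eqref{eq:almost} with $\alpha=2$. Theorem~\ref{thm:main} applies.
\end{proof}

\begin{rem}
Taubes and Wu \cite{TW} study eigensections of the Laplacian on $\mathcal I_a$ which vanish to order at least $3/2$ at the branch points. They serve as models for singularities of $\mathbb Z/2$-harmonic $1$-forms and spinors in three dimensions. These are our critical sections with constant potential. Corollary~\ref{cor:spectrum} shows that their eigenvalues, taken over all numbers and positions of branch points, have no finite accumulation point.
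\end{rem}

\appendix
\section{Proof of Lemma~\ref{lem:neck}}\label{sec:neck}
Coercivity holds as soon as $\sup_{|\zeta|\leq1}|c|$ is smaller than the first Dirichlet eigenvalue of the unit disc. Solutions on the annulus are then determined by their traces. We will represent them by single layer potentials.

\emph{Step 1: A fundamental solution.} Write $w=\zeta-\xi$. Consider the Banach space of expressions $F\log|w|+G$, where $F$ and $G$ are power series in $(w,\bar w,\xi,\bar\xi)$ that converge absolutely at radius $4$. Multiplication by $c(\xi+w)$ acts on this space with norm at most $\|c\|_{\mathcal B}$. For $i,j\geq1$, the formulas
\[
R(w^{i-1}\bar w^{j-1}):=\frac{w^i\bar w^j}{4ij},\qquad R(w^{i-1}\bar w^{j-1}\log|w|):=\frac{w^i\bar w^j}{4ij}\Big(\log|w|-\frac{i+j}{2ij}\Big)
\]
define a bounded right inverse $R$ of $\Delta_w$. So for small $c$ the series
\[
E:=\sum_{j\geq0}(Rc)^j\big(\log|w|+1\big)=(1+F)\log|\zeta-\xi|+1+G
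\]
converges. It is real and solves $\Delta_\zeta E=c(\zeta)E$ for $\zeta\neq\xi$.

We regard $F$ and $G$ as power series in $(\zeta,\bar\zeta,\xi,\bar\xi)$, absolutely convergent at radius $2$. They depend analytically on $c$, they vanish for $c=0$, and $F(0,0)=0$.

\emph{Step 2: Layer potentials.} Integrals over $\xi\in\Sph^1$ are taken with respect to normalized arc length, and $\langle\sigma\rangle$ denotes the mean of $\sigma$. The harmonic single layer potential $\sigma\mapsto\int\log|\cdot-\xi|\,\sigma(\xi)$ is bounded from $H^{-1/2}(\Sph^1)$ to $H^1_{\mathrm{loc}}(\mathbb C)$. Its trace $S_0$ on $\Sph^1$ multiplies the $j$-th Fourier mode by $-1/(2|j|)$ for $j\neq0$, and it annihilates constants. So $S_1\sigma:=S_0\sigma+\langle\sigma\rangle$ is an isomorphism from $H^{-1/2}$ onto $H^{1/2}$.

The norm of multiplication by a monomial on $H^{\pm1/2}(\Sph^1)$, or on $H^1$ of the unit disc, grows polynomially with the degree. Expanding into monomials, we see that a kernel $g\log|\zeta-\xi|$, with $g$ absolutely convergent at radius $2$, maps $H^{-1/2}(\Sph^1)$ to $H^1$ of the unit disc. This operator depends linearly and continuously on $g$.

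For $\sigma,\tau\in H^{-1/2}(\Sph^1)$ put $\tau_\varepsilon:=\tau-\langle\tau\rangle+\langle\tau\rangle/\log\varepsilon$ and
\[
\phi(\zeta):=\int_{\Sph^1}E(\zeta,\xi)\sigma(\xi)+\int_{\Sph^1}E(\zeta,\varepsilon\xi)\tau_\varepsilon(\xi).
\]
This is an $H^1$-solution on $\{\varepsilon<|\zeta|<1\}$. We show that its traces on the four circles are operators in $(\sigma,\tau)$ which extend analytically to a neighborhood of $p=0$. Note that $\tau_\varepsilon$ is affine in $1/\log\varepsilon$. Let $\theta\in\Sph^1$.

At $\zeta=t\theta$ with $t\in\{1,1/\sqrt2\}$, the first integral does not involve $\varepsilon$ and is analytic in $c$. The second one has the smooth kernel $E(t\theta,\varepsilon\xi)$, which is analytic in $(c,\varepsilon)$ near zero.

At $\zeta=\varepsilon t\theta$ with $t\in\{1,\sqrt2\}$, the first integral has the smooth kernel $E(\varepsilon t\theta,\xi)$, which is again analytic in $(c,\varepsilon)$. The kernel of the second integral is
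\[
E(\varepsilon t\theta,\varepsilon\xi)=(1+F)\log|t\theta-\xi|+1+G+(\varepsilon\log\varepsilon)\frac F\varepsilon+\log\varepsilon ,
\]
where $F$ and $G$ are evaluated at $(\varepsilon t\theta,\varepsilon\xi)$. Here $F/\varepsilon$ is analytic in $(c,\varepsilon)$, because $F(0,0)=0$. The last term contributes $\langle\tau_\varepsilon\rangle\log\varepsilon=\langle\tau\rangle$, which does not depend on $p$.

\emph{Step 3: Conclusion.} Let $T_\partial(p)$ map $(\sigma,\tau)$ to the traces of $\phi$ on the two boundary circles. Let $T_{\mathrm{int}}(p)$ map it to the traces on the two interior circles. Both are analytic in $p$, and $T_{\mathrm{int}}(p)$ is compact because its kernels are smooth. At the origin we have
\[
T_\partial(0)(\sigma,\tau)=\big(S_1\sigma,\ \langle\sigma\rangle+S_1\tau\big),
\]
which is an isomorphism. So $T_\partial(p)$ is invertible near $0$. By uniqueness for the Dirichlet problem, every solution on the annulus is then of the above form. The operator $P(p):=T_{\mathrm{int}}(p)T_\partial(p)^{-1}$ has the required properties. \qed

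\end{document}
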